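\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\pH}{{}^{p}\!H}
\DeclareMathOperator{\Hom}{Hom}
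\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\mom}{mom}

\begin{document}
\title[Branching Laws for Orthogonal Gelfand Pairs]
{Branching Laws of All Irreducible Representations for Orthogonal Gelfand Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the branching multiplicity for every pair of irreducible Casselman--Wallach representations of $SO(p,q)$ and $SO(p-1,q)$. To the Langlands parameter of the pair we attach an explicit family of quadrics and one cohomology class on it. The multiplicity is one exactly when this class vanishes and the root number condition of Gross and Prasad holds.

It follows that the order of the central pole of the Rankin--Selberg $L$-factor of a distinguished pair is at least the order of the pole at $1$ of its adjoint $L$-factor. It also follows that the Gross--Prasad recipe remains valid whenever a certain moment map is dominant.

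The proof compares symmetry breaking under translation with a theta sheaf on the space of Langlands parameters. Kobayashi's fences are the places where this sheaf changes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G=SO(p,q)$ and $G'=SO(p-1,q)$. For irreducible smooth representations $\Pi$ of $G$ and $\pi$ of $G'$, the multiplicity
\[
m(\Pi,\pi):=\dim\Hom_{G'}(\Pi\,\widehat\otimes\,\pi,\C)=[\Pi|_{G'}:\pi^\vee]
\]
is $0$ or $1$ by the theorem of Sun and Zhu \cite{SZ}. The branching problem is to decide which. Four families have been studied, with answers of quite different kinds.

\begin{enumerate}
\item \textbf{(Finite-dimensional representations)} The answer is given by interlacing of highest weights.
\item \textbf{(Generic parameters)} The answer is given by root numbers. This was conjectured by Gross and Prasad \cite{GP} and proved in \cite{Luo,CL,C1}.
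\item \textbf{(Real rank one)} Kobayashi and Speh \cite{KS15,KS18} obtained multiplicities for constituents of principal series, including all representations with trivial infinitesimal character, from the analysis of distribution kernels.
\item \textbf{(Parameters of Arthur type)} Gan, Gross and Prasad \cite{GGP} proposed a condition of relevance, which can be expressed by a moment map. See \cite{CCW} for recent progress over $p$-adic fields.
\end{enumerate}

This paper gives one criterion for all irreducible representations.

\textbf{From fences to multiplicities.}
Kobayashi \cite{Ko} proved that the multiplicity is constant along a coherent family as long as the infinitesimal characters $\lambda$ and $\nu$ do not cross a \emph{fence}, that is, as long as the half-integers among the $\lambda_i\pm\nu_j$ keep their signs. That theorem reduces the problem to one base point in each region, but does not give the value there.

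On the dual side, the numbers $\pm\lambda_i\pm\nu_j$ are the weights of a symplectic representation, and a region selects a Lagrangian subspace $F$. A Langlands parameter provides a second Lagrangian $S^+$. We show that the multiplicity is governed by the way $F\cap S^+$ jumps near the given parameter.

\textbf{A family of quadrics.}
Let $\phi$ be the Langlands parameter of $\Pi\boxtimes\pi$, and let $c$ and $d$ be the orders of the poles of $L(s,\phi_\Pi\otimes\phi_\pi)$ at $s=\frac12$ and of $L(s,\phi,\Ad)$ at $s=1$. Linear algebra produces from $\phi$ a family $Q_t$ of quadratic forms on $\C^c$, parametrized by small $t\in\C^d$, with $Q_0=0$. Let $t$ run over a generic affine hyperplane passing close to the origin, and let $\mathcal Q_\phi$ be the total space of the quadrics $\{Q_t=0\}\subset\PP^{c-1}$. The class of a point of $\PP^{c-1}$ pulls back to a class
\[
\ob(\phi)\in H^{2c-2}(\mathcal Q_\phi).
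\]

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
Let $\Pi$ and $\pi$ be any irreducible representations of $G$ and $G'$. Then $m(\Pi,\pi)=1$ if and only if $\ob(\phi)=0$ and the tempered Langlands data of $(\Pi,\pi)$ satisfy the root number condition of Gross and Prasad.
\end{theorem}

No assumption of unitarity, integrality or regularity is made. The class $\ob(\phi)$ is the exact obstruction for an invariant form on the standard module to descend to the Langlands quotient. It is nonzero if $c<d$, and it is zero if the linear part of $Q$ defines a dominant moment map (Corollaries~\ref{cor:poles} and~\ref{cor:moment}). Neither test is sharp in general (Examples~\ref{ex:linear} and~\ref{ex:nonlinear}).

The criterion is topological. Since $\mathcal Q_\phi$ is semialgebraic, it is a finite computation for each $\phi$, but we do not give a combinatorial rule for it. For the full orthogonal groups, the theorem determines the sum of the multiplicities of $\pi$ and $\pi\otimes\det$.

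\textbf{Related work.}
A branching law for all irreducible representations was obtained for $p$-adic general linear groups by Chan \cite{Chan}, by means of derivatives. Translation of symmetry breaking operators was developed in \cite{HKS,KS25,Ko}. Our Proposition~\ref{prop:scalar} is a spin analogue of the scalar identity of \cite{Ko} and is proved by the same method.

We compare projective modules with sheaves on the Adams--Barbasch--Vogan space \cite{ABV} by Soergel's method \cite{So}, using localization in codimension one as in \cite{AJS}. For regular integral infinitesimal character, an equivalence of this kind is due to Bezrukavnikov and Vilonen \cite{BV}. Here the functor of $G'$-coinvariants itself plays the role of Soergel's functor, so that the equivalence carries information on branching. The theta sheaf is Lysenko's \cite{Ly}. That it should be dual to the Gross--Prasad period is suggested by \cite{BFT} and by relative Langlands duality \cite{BSV}.

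\textbf{Convention.}
$\N=\{0,1,2,\dots\}$. Lie algebras are complexified. Sheaves and cohomology have complex coefficients, and functors on sheaves are derived.

\section{Preliminaries}

We recall what is known for standard modules, and then define the obstruction class.

\subsection{General Background}

Let $V=V'\oplus\R f$ be an orthogonal sum of nondegenerate real quadratic spaces, $G=SO(V)$ and $G'=SO(V')$. Representations are smooth Fr\'echet representations of finite length and moderate growth. An irreducible $\Pi$ is the unique irreducible quotient of a standard module $\St\Pi$. The latter is induced from essentially tempered representations of general linear groups and a tempered representation $\Pi_0$ of a smaller special orthogonal group.

We say that $(\Pi,\pi)$ \emph{satisfies the root number condition} if $(\Pi_0,\pi_0)$ is the member of its tempered Vogan packet attached to the character of \cite{GP}.

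\begin{fact}\label{fact:chen}
(1) (\cite{C1,C2}) The number $m(\St\Pi,\St\pi)$ equals the Bessel multiplicity of $(\Pi_0,\pi_0)$.

(2) (\cite{Luo,CL}) That multiplicity is $1$ if the root number condition holds, and $0$ otherwise.

(3) (\cite{C1,C2}) Let $\Pi,\pi$ have finite length, and let $V''=V\oplus\R f'$ with $f$ and $f'$ of opposite signs. For $s$ outside a countable set, the induced representation $|\cdot|^s\rtimes\pi$ of $SO(V'')$ satisfies $m(|\cdot|^s\rtimes\pi,\Pi)=m(\Pi,\pi)$.
\end{fact}

\subsection{Quadrics Attached to a Langlands Parameter}\label{subsec:quadrics}

Let $\phi=(\phi_\Pi,\phi_\pi)$. One component is symplectic and the other orthogonal, so their tensor product is a symplectic space $(S,\omega)$. Let $\check{\mathfrak g}$ be the Lie algebra of the dual group of $G\times G'$. As in \cite{ABV}, write
\[
\phi(z)=z^\xi\bar z^{\tilde\xi}\quad(z\in\C^\times),\qquad y=\exp(\pi i\xi)\phi(j).
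\]
Then $y^2=\exp(2\pi i\xi)$, and $\tilde\xi=\Ad(y)\xi$ commutes with $\xi$.

Let $F$ and $\bar F$ be the sums of the eigenspaces of $\xi$ in $S$ with eigenvalues in $\frac12+\N$ and in $-\frac12-\N$. On $F\oplus\bar F$ we have $y^2=-1$, and the eigenspaces $S^\pm$ of $y$ for $\pm i$ are Lagrangian. Let $\bar{\mathfrak n}\subset\check{\mathfrak g}$ be the sum of the eigenspaces of $\operatorname{ad}\xi$ with negative integral eigenvalues. Put
\[
C=F\cap S^+,\qquad D=\bar F\cap S^-,\qquad
N=\{t\in\bar{\mathfrak n}:\Ad(y)t=-t\}.
\]
The form $\omega$ puts $C$ and $D$ in duality. The formulas for the $\Gamma$-factors of irreducible representations of $W_\R$ show that $c:=\dim C$ and $d:=\dim N$ are the orders of poles named in the introduction.

The space $D\oplus(S^+\cap D^\perp)$ is a Lagrangian complement to $F$. Hence, for small $t\in N$ and for $v\in C$, there is a unique $w\in\exp(t)F$ such that $w-v$ lies in this complement. Define
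\begin{equation}\label{eq:Q}
Q_t(v):=\omega(w,v)=\omega(tv,v)+O(\|t\|^2).
\end{equation}
The radical of $Q_t$ is isomorphic to $\exp(t)F\cap S^+$. Choose a generic $\ell\in N^*$ and $0<\delta\ll\epsilon\ll1$, and put
\[
\Lk=\{t\in N:\|t\|\le\epsilon,\ \ell(t)=\delta\},\qquad
\mathcal Q_\phi=\{(t,[v])\in\Lk\times\PP(C):Q_t(v)=0\}.
\]

\begin{definition}
If $c\ge1$, the \emph{obstruction class} $\ob(\phi)\in H^{2c-2}(\mathcal Q_\phi)$ is the pull-back of the class of a point of $\PP(C)$. If $c=0$, we put $\ob(\phi)=1\in H^0(\Lk)$, which vanishes exactly when $d=0$.
\end{definition}

For a constructible complex $\mathcal A$ near $0\in N$, the Morse group $\Psi(\mathcal A)$ is defined by the triangle
\begin{equation}\label{eq:morse}
\Psi(\mathcal A)\longrightarrow\mathcal A_0\longrightarrow R\Gamma(\Lk,\mathcal A).
\end{equation}
For generic $\ell$ one has $H^k\Psi(\mathcal A)=\Psi(\pH^k\mathcal A)$, where $\pH^k$ is perverse cohomology \cite{GM}. Take for $\mathcal A$ the direct image of the constant sheaf of the family of quadrics. Then $\ob(\phi)=0$ if and only if the morphism from $\mathcal A$ to the skyscraper $H^{2c-2}(\PP(C))[2-2c]$ is nonzero on perverse cohomology. Thus the vanishing of $\ob(\phi)$ is independent of the choices. For the same reason, $\ell$ may be replaced by any holomorphic function vanishing at $0$ with generic differential.

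\section{Main Results}

\subsection{The Branching Law}

\begin{theorem}\label{thm:main}
Let $\Pi$ and $\pi$ be irreducible representations of $SO(V)$ and $SO(V')$, with Langlands parameter $\phi$. Then
\begin{equation}\label{eq:main}
m(\Pi,\pi)=
\begin{cases}
m(\St\Pi,\St\pi)&\text{if }\ob(\phi)=0,\\
0&\text{if }\ob(\phi)\ne0.
\end{cases}
\end{equation}
Consequently, $m(\Pi,\pi)=1$ if and only if $\ob(\phi)=0$ and $(\Pi,\pi)$ satisfies the root number condition.
\end{theorem}

The last sentence follows from \eqref{eq:main} and Fact~\ref{fact:chen}(1),(2).

\subsection{Poles of $L$-Factors and the Moment Map}

\begin{corollary}\label{cor:poles}
If $m(\Pi,\pi)\neq0$, then
$L(s+\frac12,\phi_\Pi\otimes\phi_\pi)/L(s+1,\phi,\Ad)$ has no zero at $s=0$.
\end{corollary}

\begin{proof}
We must show that $\ob(\phi)=0$ implies $c\ge d$, and may assume $c,d\ge1$. Let $\mathcal U$ be the complement of the family of quadrics in $N\times\PP(C)$, over a neighbourhood of $0$, and let $\mathcal A=\pr_!\C_{\mathcal U}$. The projection is affine, so $\mathcal A$ lies in perverse degrees $\ge d+c-1$ by Artin vanishing. If $\ob(\phi)=0$, the point class on $\Lk\times\PP(C)$ comes from a nonzero element of $H^{2c-2}(\Lk,\mathcal A)$. Since $\mathcal A_0=0$, this gives $H^{2c-1}\Psi(\mathcal A)\ne0$. Hence $2c-1\ge d+c-1$.
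\end{proof}

Define the moment map $\mom\colon C\to N^*$ by $\mom(v)(t)=\omega(tv,v)$.

\begin{corollary}\label{cor:moment}
If $\mom$ is dominant, then $\ob(\phi)=0$, so $m(\Pi,\pi)$ is given by the root number condition. If $Q_t$ is linear in $t$ and $\mom$ is not dominant, then $m(\Pi,\pi)=0$.
\end{corollary}

\begin{proof}
The case $c=0$ is clear. If $\mom$ is dominant, take a generic $v$ and use $t\mapsto Q_t(v)$ in place of $\ell$. Then $\mathcal Q_\phi\to\PP(C)$ misses $[v]$, so $\ob(\phi)=0$.

Suppose that $Q_t$ is linear and $\ell\notin\overline{\mom(C)}$. We may assume $\mom\ne0$. Let $\Gamma$ be the closure of the graph of $\PP(C)\dashrightarrow\PP(N^*)$. Send $([v],[\ell'])\in\Gamma$ to $(t,[v])$, where $t$ is the shortest solution of $\ell(t)=\delta$, $\ell'(t)=0$. For small $\delta$ this is a continuous map $\Gamma\to\mathcal Q_\phi$ of degree one over $\PP(C)$. Hence $\ob(\phi)\neq0$.
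\end{proof}

\begin{example}\label{ex:linear}
Let $\Pi$ be the spherical representation of $SO(a+1,a)$ with parameter $(|\cdot|^s\oplus|\cdot|^{-s})^{\oplus a}$, where $s\in\frac12+\N$. Let $\pi$ be tempered, and let $k$ be the order of the pole of its standard $L$-factor at $\frac12-s$. Then $N\simeq\operatorname{Sym}^2\C^a$ and $C\simeq\C^a\otimes\C^k$. The form $Q_t$ is linear in $t$ because $tC\subset D$, and $\mom$ is the Gram matrix of $a$ vectors in $\C^k$. So $\ob(\phi)=0$ if and only if $k\ge a$. The case $(a,k)=(3,2)$ shows that $c\ge d$ is not sufficient.
\end{example}

\begin{example}\label{ex:nonlinear}
For the trivial representations of $SO(1,4)\supset SO(4)$ one has $c=d=2$. The element $\xi+\tilde\xi$ acts on $C$ by $3$, and on $N$ with eigenvalues $-6$ and $-3$. So $\mom$ is not dominant. Nevertheless $\ob(\phi)=0$, because the multiplicity is one. Thus the nonlinear terms of \eqref{eq:Q} are needed.
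\end{example}

\subsection{Outline of the Proof}

The essential case is the following.

\begin{theorem}\label{thm:split}
Formula \eqref{eq:main} holds for $SO(b,b)\supset SO(b-1,b)$ with $b\ge4$.
\end{theorem}

The argument follows the chain
\[
\text{Theorem~\ref{thm:equiv} and Proposition~\ref{prop:support}}
\Longrightarrow\text{Theorem~\ref{thm:split}}
\Longrightarrow\text{Theorem~\ref{thm:main}}.
\]
The second implication is proved in Section~\ref{sec:red} and the first in Section~\ref{sec:final}. Theorem~\ref{thm:equiv} compares coinvariants with the theta sheaf. Its two sides are prepared in Sections~\ref{sec:transl} and~\ref{sec:theta}.

\section{Reduction to the Split Case}\label{sec:red}

We first express multiplicities algebraically. We then enlarge the pair one dimension at a time.

\subsection{Coinvariants}

Let $\bG=G\times G'$, and let $H$ be the diagonal copy of $G'$. Choose a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\fs$ for $\bG$ compatible with $H$. Let $K\supset K_H$ be the complexified maximal compact subgroups, $\fq=\fs\cap\fh^\perp$, and $Z$ the center of $U(\mathfrak g)$. Classical invariant theory gives $\gr Z\simeq\C[\fh^\perp]^H$.

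For a $(\mathfrak g,K)$-module $M$ and a finite-dimensional $K$-module $\tau$, put
\[
\Phi(M)=(M/\fh M)_{K_H},\qquad P_\tau=U(\mathfrak g)\otimes_{U(\mathfrak k)}\tau .
\]
The functor $\Phi$ is right exact, and $P_\tau$ is projective. The Poincar\'e--Birkhoff--Witt theorem gives
\begin{equation}\label{eq:gr}
\gr P_\tau=\C[\fs]\otimes\tau,\qquad
\gr\Phi(P_\tau)=(\C[\fq]\otimes\tau)^{K_H}.
\end{equation}

\begin{lemma}\label{lem:inv}
Let $n=\dim V'$ and let $r$ be the real rank of $\bG$. Restriction is an isomorphism $\C[\fs]^K\simeq\C[\fq]^{K_H}$. The generic stabilizer of $K_H$ in $\fq$ is $M_H=SO(n-r,\C)$.
\end{lemma}

\begin{proof}
The space $\fq$ consists of the skew operators $X$ on $V_\C$ that exchange the positive and negative parts. For generic $X$, orthonormalize $f,Xf,\dots,X^rf$. On their span $X$ becomes tridiagonal with $r$ nonzero entries, and on the orthogonal complement it vanishes. This gives the stabilizer.

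The characteristic polynomials of $X$ and of its compression to $V'_\C$ determine the entries up to sign. If $r<n$, all sign changes are realized in $K_H$. If $r=n$, there are two classes of signs, and the Pfaffian separates them. Hence $\fq/\!/K_H\to\fs/\!/K$ is birational. It is finite, because $\fq/\!/K_H\to\fh^\perp/\!/H$ is finite by Luna's theorem \cite{Lu}. The target is normal, so the map is an isomorphism.
\end{proof}

The next argument follows a pattern used for symmetric spaces in \cite{BD}.

\begin{lemma}\label{lem:auto}
For representations of finite length, $m(\Pi,\pi)=\dim\Phi((\Pi\boxtimes\pi)_K)$.
\end{lemma}

\begin{proof}
Choose a polynomial subalgebra $Z_0\subset Z$ such that $\gr Z_0\to\C[\fs]^K$ is injective and finite, of degree $k$ say. By \eqref{eq:gr} and Lemma~\ref{lem:inv}, $\Phi(P_\tau)$ is a finitely generated torsion-free $Z_0$-module of rank $k\dim\tau^{M_H}$.

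Let $M_0A_0N_0$ be a minimal parabolic subgroup of $\bG$, with little Weyl group $W_0$. The stabilizer of a point of the open $H$-orbit on the real flag manifold is the diagonal subgroup $SO(n-r)$ of $M_0$. Its complexification is $K$-conjugate to $M_H$. Integration over this orbit gives $\dim\sigma^{SO(n-r)}$ generically independent meromorphic families of continuous $H$-invariant forms on the principal series $I(\sigma,\nu)$; see \cite{Fr}. Compose them with the maps $P_\tau\to I(\sigma,\nu)$ given by $\Hom_{M_0}(\tau,\sigma)$.

For a very general character $z$ of $Z_0$, each $\sigma$ admits $k|W_0|$ values of $\nu$ lying over $z$. The corresponding principal series are irreducible, and they are inequivalent apart from the free action of $W_0$. So we obtain $k\dim\tau^{M_H}$ independent forms on the fibre of $\Phi(P_\tau)$ at $z$. Now let $z_0$ be any character. By torsion-freeness, after clearing denominators our families embed $\mathcal O_{z_0}\otimes_{Z_0}\Phi(P_\tau)$ in a finite sum of analytic local rings $\mathcal O_\nu$, each finite over $\mathcal O_{z_0}$.

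Let $M$ be a Harish-Chandra module with generalized infinitesimal character over $z_0$, and let $\eta\in\Phi(M)^*$. Choose a surjection $P_\tau\to M$. By the Artin--Rees lemma, the pull-back of $\eta$ is a finite combination of Taylor coefficients of our families. Hence it comes from a continuous form on a representation $J$ of finite length, built from jets of principal series, through a map $P_\tau\to J_K$. Shrinking $J$, we may assume that this map is onto. Both forms then descend to the push-out of $M\leftarrow P_\tau\to J_K$. Since Casselman--Wallach globalization is exact, $\eta$ is continuous.
\end{proof}

\subsection{Cohomological Induction}

Let $V''=V\oplus\R f'$, where now $f$ and $f'$ have the same sign, say positive. Let $X$ be the variety of isotropic lines in $V''_\C$, and $X^+$ the closed orbit of lines in the positive part. The corresponding $\theta$-stable parabolic has Levi subgroup $SO(2)\times G'$.

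For $a\gg0$, let $\mathcal M$ be the $\mathcal D$-module direct image from $X^+$ whose bottom layer is the equivariant sheaf with fibre $\C_a\otimes\pi_{K}$. Then $\mathcal R_a\pi:=\Gamma(X,\mathcal M)$ is cohomologically induced in the good range \cite{Os}. This functor carries irreducible modules to irreducible modules and standard modules to standard modules. It extends the Langlands datum by a character of $SO(2)$, and our normalization by the bottom layer leaves the characters of the $GL(1)$ factors unchanged; see \cite[\S\S8.1--8.2]{V81} and \cite[Chap.~XI]{KV}. So the parameter of $\mathcal R_a\pi$ is $\phi_\pi\oplus\operatorname{Ind}_{\C^\times}^{W_\R}(z^{a'}\bar z^{-a'})$ with $a'$ large.

\begin{lemma}\label{lem:coh}
For $\Pi,\pi$ of finite length and $a\gg0$, one has $m(\mathcal R_a\pi,\Pi)=m(\Pi,\pi)$.
\end{lemma}

\begin{proof}
Let $X_0\subset X$ be the divisor of lines in $V_\C$. It is transversal to $X^+$. Moreover $X\setminus X_0=G_\C/G'_\C$, and $X^+\setminus X_0$ is the affine orbit $K_G/K_{G'}$ of the complexified maximal compact subgroup of $G$. By \cite{Os}, the sections of $\mathcal M$ over $X\setminus X_0$ form the module $\operatorname{ind}\pi_K$ obtained by Hecke algebra induction from $(\mathfrak{so}(V'),K_{G'})$ to $(\mathfrak{so}(V),K_G)$. Restriction embeds $\mathcal R_a\pi$ in this module.

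The cokernel is filtered by submodules of $\Gamma(X_0,\mathcal M(kX_0)|_{X_0})$ with $k\ge1$. On the $k$-th sheaf, the nilradical of an isotropy algebra in $\mathfrak{so}(V)$ acts by zero, and the $\mathfrak{gl}(1)$ factor acts by a scalar. Its sections are therefore killed by the central element $\prod_i(\lambda_i^2-a_k^2)$, where $a_k=a+k+O(1)$. For $a\gg0$, all these elements are invertible on $\Pi$. By Wigner's lemma, the tensor product of the cokernel with $\Pi_K$ has no relative Lie algebra homology. Hence $\mathcal R_a\pi\otimes\Pi_K$ and $\operatorname{ind}\pi_K\otimes\Pi_K$ have the same coinvariants. Shapiro's lemma and Lemma~\ref{lem:auto} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:split}]
We may replace $(\Pi,\pi)$ by $(\mathcal R_a\pi,\Pi)$ with $a$ large, or by $(|\cdot|^s\rtimes\pi,\Pi)$ with $s$ large, real and very general. Both operations preserve irreducible modules and standard modules. By Lemma~\ref{lem:coh} and Fact~\ref{fact:chen}(3), they preserve both multiplicities in \eqref{eq:main}.

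They also preserve $(N,C,Q)$. Indeed, $\xi$ and $\tilde\xi$ are both positive on $C$ and both negative on $N$. In the first operation, the new nonzero eigenvalues of $\xi$ and $\tilde\xi$ have opposite signs. In the second, they are not in $\frac12\Z$.

Assume that $f$ is positive. Add positive lines by the first operation until $p\ge\max(q+2,4)$. Add one negative line by the second. Then add negative lines by the first until the signature is $(p,p)$. Up to the sign of the form, this is the pair of Theorem~\ref{thm:split}.
\end{proof}

\section{Translation of Coinvariants}\label{sec:transl}

From now on $G=SO(b,b)$ and $G'=SO(b-1,b)$ with $b\ge4$. In this section we describe $\Phi$ on projective modules in terms of root data.

\subsection{The Setting}

In order to translate by minuscule representations, we replace $\bG$ by
\[
\bG=(\operatorname{GSpin}(V)\times\operatorname{GSpin}(V'))/\mathbb G_m .
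\]
This group contains $H$, and its real points map onto $G\times G'$. Pulling back changes neither multiplicities nor $(N,C,Q)$. Lemma~\ref{lem:inv} persists, with $M_H=1$.

The dual group $\check G\subset GSO(2b)\times GSp(2b-2)$ acts symplectically on $S$. Let $T$ be its maximal torus, $W$ its Weyl group, and $R=\C[\mathfrak t]$. Then $Z=R^W$ and $\gr Z=\C[\fs]^K$. In coordinates $(\lambda_1,\dots,\lambda_b;\nu_1,\dots,\nu_{b-1};\kappa)$, the weight lattice of $\bG$ is
\[
\Lambda=X_*(T)=\Z^{2b}\cup(\Z+\tfrac12)^{2b}.
\]
The letter $\beta$ denotes a root of $\check G$, and $\alpha$ a weight $\pm\lambda_i\pm\nu_j$ of $S$. No $\alpha$ is proportional to a root, and $W$ permutes the $\alpha$ transitively. Every root is primitive, and no coroot lies in $2\Lambda$.

A \emph{step} is an element $\mu\in\{\pm\frac12\}^{2b}$. The steps generate $\Lambda$. They are the weights of four minuscule representations $E$ of $\bG$, tensor products of spin representations, each with a line of $H$-fixed vectors. Every $\alpha$ and every $\beta$ takes values in $\{0,\pm1\}$ on steps. The polynomials
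\[
g_\mu=\prod_{\alpha(\mu)=1}(\alpha+\tfrac12),\qquad
\varphi_\mu=\prod_{\beta(\mu)=1}\beta
\]
both have degree $b(b-1)$.

For $\sigma\in\Lambda/2\Lambda=\widehat{M_0}$, let $I_\sigma$ be the universal principal series over $R$. Its fibre at $\xi\in\mathfrak t$ has infinitesimal character $\xi$.

\begin{lemma}\label{lem:basic}
{\rm(1)} $\Phi(P_\tau)$ is a reflexive $Z$-module of rank $\dim\tau$, and $\Phi(P_{\mathbf 1})=Z$.

{\rm(2)} $\Hom(P_\tau,P_{\tau'})$ is a free $Z$-module of rank $\dim\Hom_{M_0}(\tau,\tau')$.

{\rm(3)} If a prime $\fp\subset R$ contains no $\beta-k$ with $k\in\Z$, then
\[
R_\fp\otimes_ZP_\tau\simeq\bigoplus_\sigma\Hom_{M_0}(\tau,\sigma)^*\otimes(I_\sigma)_\fp .
\]
\end{lemma}

\begin{proof}
(1) The group $K_H$ has only finitely many characters. Hence coprime invariants remain coprime in $\C[\fq]$, and they form a regular sequence on $\gr\Phi(P_\tau)$. So this module is reflexive. Reflexivity amounts to the bounds $\operatorname{codim}\operatorname{supp}\Ext^j(-,Z)\ge j+2$ for $j\ge1$, and these pass from the graded module to the filtered one. The rest follows from Lemma~\ref{lem:inv}.

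(2) This is the theorem of Kostant and Rallis \cite{KR}.

(3) At a very general point of $V(\fp)$, the fibres of the $I_\sigma$ are irreducible and pairwise inequivalent. So the natural map is onto. By (2), the $K$-isotypic parts of the two sides are free of the same rank.
\end{proof}

\subsection{A Scalar Identity for Spin Representations}

The algebra $A_E=(U(\mathfrak g)\otimes\operatorname{End}E)^{\bG}$ acts on $M\otimes E$ for every $M$. If $M$ is a generic Verma module with parameter $\xi$, then $x\in A_E$ acts on the summand with parameter $\xi+\mu$ by a polynomial $x_\mu(\xi)$. The map $x\mapsto x_\mu$ is a filtered isomorphism $A_E\simeq R^{W_\mu}$, by Broer's restriction theorem \cite{Br} for the small module $\operatorname{End}E$. Using this map, put
\[
\Theta_\mu M=R\otimes_{A_E}(M\otimes E).
\]
Fix $H$-invariant vectors $v\in E$ and $v^*\in E^*$ with $v^*(v)=1$. Tensoring with $v$ gives a natural $R$-linear map
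\[
a\colon R\otimes_Z\Phi(M)\longrightarrow\Phi(\Theta_\mu M).
\]

For dominant regular $\xi\in\rho+\Lambda$, let $E(\xi)$ be the finite-dimensional representation with infinitesimal character $\xi$. It is a quotient of the fibre of $I_{\xi-\rho}$ at $\xi$. One has $\Phi(E(\xi))\ne0$ exactly when $\lambda_1>\nu_1>\dots>\nu_{b-1}>|\lambda_b|$.

Put $\alpha_0=\nu_1-\lambda_1$. A \emph{boundary point of type $\sigma$} is a sufficiently regular interlacing $\xi\in\rho+\sigma+2\Lambda$ with $\alpha_0(\xi)=-\frac12$. If $\alpha_0(\sigma)$ is even, these points are Zariski dense in that hyperplane.

\begin{proposition}\label{prop:scalar}
There is a natural $R$-linear map $a'\colon\Phi(\Theta_\mu M)\to R\otimes_Z\Phi(M)$ with $a'a=g_\mu$.
\end{proposition}

\begin{proof}
The trace $\operatorname{tr}x=\sum_\mu x_\mu/\varphi_\mu$, summed over the weights of $E$, identifies $A_E$ with $\Hom_Z(A_E,Z)$. Contraction with $v^*$ therefore gives a map
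\[
\Phi(M\otimes E)\to\Hom_Z(A_E,\Phi(M))\simeq A_E\otimes_Z\Phi(M),
\]
and $a'$ is its base change. For $x\in A_E$, the element $\langle v^*,xv\rangle\in U(\mathfrak g)^H$ is congruent modulo $\fh U(\mathfrak g)$ to a unique element of $Z$, of degree at most $\deg x$. This element is $\operatorname{tr}(Bx)$ for a fixed $B\in A_E$. Then $a'a=B_\mu$ and $\deg B_\mu\le b(b-1)$. Also $B\neq0$, since $\operatorname{tr}B=1$.

Let $\alpha_0(\mu)=1$ and let $\xi$ be a boundary point. The scalar $B_\mu(\xi)$ on $\Phi(E(\xi))\ne0$ factors through $\Phi(E(\xi+\mu))=0$. Hence $\alpha_0+\frac12$ divides $B_\mu$. By $W$-symmetry $g_\mu$ divides $B_\mu$ for every $\mu$. The quotient is a nonzero constant, which we absorb in $a'$.
\end{proof}

Generically, $\Theta_\mu$ sends $I_\sigma$ to $I_{\sigma+\mu}$ with the parameter shifted by $\mu$. By Proposition~\ref{prop:scalar} for $\pm\mu$, all the $\Phi(I_\sigma)$ have the same rank over $R$. This rank is one, since $\Phi(P_{\mathbf 1})=Z$. It follows that, for $M=P_\tau$, the map $a$ is injective and becomes bijective when $g_\mu$ is inverted.

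At a prime $\fp=(\alpha+\frac12)$ with $\alpha(\mu)=1$, Lemma~\ref{lem:basic}(3) applies. On each summand $I_\sigma$, one of $a,a'$ is invertible and the other has a simple zero.

\begin{lemma}\label{lem:parity}
At $\fp$, the map $a$ is invertible on $I_\sigma$ if and only if $\alpha(\sigma)$ is even.
\end{lemma}

\begin{proof}
Suppose that $\alpha(\sigma)$ is even. By symmetry let $\alpha=\alpha_0$. A single $P_\tau$ maps onto $E(\xi)$ for all boundary points of type $\sigma$, because each $E(\xi)$ is a summand of the tensor product of a $K$-spherical representation with a fixed one.

Let $e_\sigma$ be the projection of $R_\fp\otimes_ZP_\tau$ onto the summands $I_\sigma$. If $a'$ were invertible on $I_\sigma$, there would be $h\in R\setminus\fp$ such that $he_\sigma$ is defined over $R$ and maps $R\otimes_Z\Phi(P_\tau)$ into the image of $a'$. Specialize at $\xi$ and map to $E(\xi)$. We find that $h(\xi)\Phi(E(\xi))$ lies in the image of $\Phi(E(\xi+\mu))=0$. So $h$ vanishes at all these boundary points, contradicting $h\notin\fp$.

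If $\alpha(\sigma)$ is odd, take $\alpha=-\alpha_0$ and let $\xi+\mu$ run over the boundary points of type $\sigma+\mu$. Now $\Phi(E(\xi))=0$ and $\Phi(E(\xi+\mu))\ne0$. The same argument shows that $a$ is not invertible.
\end{proof}

\subsection{Full Faithfulness}

By Lemma~\ref{lem:basic}(3), the space $\operatorname{Frac}R\otimes_Z\Phi(P_\tau)$ is graded by $\sigma$.

\begin{proposition}\label{prop:ff}
The functor $\Phi$ identifies $\Hom(P_\tau,P_{\tau'})$ with the module of $Z$-linear maps $\Phi(P_\tau)\to\Phi(P_{\tau'})$ that preserve this grading.
\end{proposition}

\begin{proof}
The first module is free and the second is torsion-free. So it suffices to compare them at primes of height at most one. At the primes of Lemma~\ref{lem:basic}(3) they agree, since $\Phi(I_\sigma)_\fp$ is free of rank one.

Every other such prime of $Z$ is generated by an element $z$ whose symbol is a product of roots. We must show that $u$ is divisible by $z$ whenever $\Phi(u)$ is. By induction on $\deg u$, it suffices to prove this for symbols, with $z$ an irreducible factor of the discriminant. Thus $u\colon\fs\to\Hom(\tau,\tau')$ is a $K$-equivariant polynomial map sending $(\C[\fq]\otimes\tau)^{K_H}$ into $z\,\C[\fq]\otimes\tau'$.

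By Lemma~\ref{lem:inv} there is $X\in\fq$ over a generic point of $\{z=0\}\subset\mathfrak t/W$. No $\alpha$ vanishes at this point. Over the locus where no $\alpha$ vanishes, $\fh^\perp\to\mathfrak t/W$ is a principal $H_\C$-bundle \cite[\S14]{NV}. Therefore $X$ is regular, and its $K_H$-orbit is closed and free. Covariants then take arbitrary values at $X$, so $u(X)=0$.

The centralizer of the semisimple part $X_s$ has semisimple rank one. Its nilpotent elements in $\fs$ form two lines. These are exchanged by an element of $M_0$, because no root of $\bG$ lies in $2\Lambda$. So $KX$ is dense in its fibre in $\fs$. The map $\fs\to\mathfrak t/W$ is smooth at $X$ by \cite{KR}. Hence $u$ vanishes on the reduced divisor $z=0$, and $z$ divides $u$.
\end{proof}

\subsection{Lattices}

Fix a coset of $\Lambda$ in $\mathfrak t$. For $\xi$ in this coset, the finite set
\[
Y=\{y\in T:y^2=\exp(2\pi i\xi)\}
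\]
is independent of $\xi$. We identify $\Lambda/2\Lambda$ with $Y$ by $y=\exp\pi i(\xi-\sigma)$. We identify the completion of $R$ at $\xi$ with $\hat R=\C[[\mathfrak t]]$ by translation. The completion of $Z$ is then $\hat Z_\xi=\hat R^{W_\xi}$. Put $\mathbb K=\operatorname{Frac}\hat R$.

A \emph{lattice at $\xi$} is a finitely generated reflexive $\hat Z_\xi$-module $\mathsf M$ with a grading of $\mathbb K\otimes\mathsf M$ by $Y$. Morphisms are $\hat Z_\xi$-linear maps preserving the grading. A \emph{path} is a sequence $\gamma=(\xi_0,\dots,\xi_k)$ whose successive differences are steps.

\begin{definition}\label{def:lattice}
We define a lattice $\mathsf M_\gamma$ at the end point of $\gamma$, with an element $1_\gamma$. For $\gamma=(\xi)$, it is $\hat Z_\xi$ in degree $\exp(\pi i\xi)$, with $1_\gamma=1$.

Let $\gamma$ end at $\xi$, and let $\gamma'=(\gamma,\xi')$. Then $\mathsf M_{\gamma'}$ is the reflexive $\hat R$-submodule of $\mathbb K\otimes\mathsf M_\gamma$ with the following localizations in height one. At a prime $(\alpha)$ with $\alpha(\xi)=-\frac12$ and $\alpha(\xi')=\frac12$, it is obtained from $\hat R\otimes\mathsf M_\gamma$ by multiplying by $\alpha^{-1}$ in the degrees $y$ with $y^\alpha=i$. At all other primes it equals $\hat R\otimes\mathsf M_\gamma$.

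We put $1_{\gamma'}=1\otimes1_\gamma$. The space $\mathbb K\otimes_{\hat Z_{\xi'}}\mathsf M_{\gamma'}$ is the sum of the twists of $\mathbb K\otimes\mathsf M_\gamma$ by $w\in W_{\xi'}$. The twist by $w$ of degree $y$ is placed in degree $wy$.
\end{definition}

Let $\mathcal C_\xi$ be the category of finitely generated $(\hat Z_\xi\otimes_ZU(\mathfrak g),K)$-modules. Its simple objects are the irreducible representations with infinitesimal character $\xi$, and they have projective covers. Define
\[
P_{(\xi)}=\hat Z_\xi\otimes_ZP_{\mathbf 1},\qquad
P_{\gamma'}=\text{the completion at $\xi$ of }\Theta_{\xi'-\xi}P_\gamma .
\]
These are projective objects. Indeed, $P_{\gamma'}$ is a sum of $|W_\xi\cap W_{\xi'}|$ copies of the usual translate of $P_\gamma$.

\begin{proposition}\label{prop:group}
The functor $\Phi$ is fully faithful from the projective objects of $\mathcal C_\xi$ to lattices, and $\Phi(P_\gamma)\simeq\mathsf M_\gamma$. Every indecomposable projective is a summand of some $P_\gamma$. For $M\in\mathcal C_\xi$, the module $\Phi(M)$ is spanned by the images of the $1_\gamma$ under morphisms $P_\gamma\to M$.
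\end{proposition}

\begin{proof}
Full faithfulness follows from Proposition~\ref{prop:ff} by flat base change. The isomorphism is given inductively by $a$, using Proposition~\ref{prop:scalar} and Lemma~\ref{lem:parity}. Note that, for $\alpha(\xi)=-\frac12$, one has $y^\alpha=i$ exactly when $\alpha(\sigma)$ is odd.

The variety $\bG/H\simeq\operatorname{GSpin}(V)$ has its coordinate ring generated by the matrix coefficients $\langle e^*,gv\rangle$ of the representations $E$. The same then holds for its closed subvariety $K/K_H$. Averaging over $K$, every $K_H$-fixed vector in a $K$-module is a sum of images of vectors $v_1\otimes\dots\otimes v_k$ under $K$-maps from $E_1\otimes\dots\otimes E_k$. Moreover, every $K$-type occurs in such a tensor product.

Finally, $P_{E_1\otimes\dots\otimes E_k}=P_{\mathbf 1}\otimes E_1\otimes\dots\otimes E_k$. After completion, the idempotents of the algebras $A_{E_j}$ split this module into pieces indexed by paths. Each piece is a quotient of $P_\gamma$, by a map sending $1_\gamma$ to the component of $1\otimes v_1\otimes\dots\otimes v_k$.
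\end{proof}

\section{The Theta Sheaf and Fences}\label{sec:theta}

We now construct the counterparts on the dual side of the functor $\Phi$ and the map $a$.

\subsection{The Theta Sheaf}

For a vector space $I$, define a complex on the space of quadratic forms on $I$ by
\[
\Gamma_I=\pr_!\,\C_{\{(Q,v)\,:\,\operatorname{Re}Q(v)\ge0\}}[\dim I].
\]
It is the Fourier transform of the direct image of $\C_I[\dim I]$ under the finite map $v\mapsto v^2$. So it is a shifted semisimple perverse sheaf.

At a form of corank $k$, the stalk is a line in degree $k$, on which $v\mapsto-v$ acts by $(-1)^{\dim I-k}$. Its monodromy is that of the square root of the discriminant on $I/\operatorname{rad}Q$. Hence $\Gamma_I$ is the sum of the intersection complexes of these local systems on the strata of coranks $0$ and $1$.

Fix a Lagrangian $J$ in a symplectic space, and let $S^+$ vary in the Lagrangian Grassmannian. We work on the $\{\pm1\}$-gerbe of square roots of $\det J\otimes\det S^+$. On the stratum $\dim(J\cap S^+)=k$, the symplectic form identifies this line bundle with $\det(J\cap S^+)^{2}$. This defines a local system of rank one. For $k=0,1$, let $\cG_J^k$ be its intersection complex, placed generically in degree $k$. The \emph{theta sheaf} \cite{Ly} is
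\[
\cG_J=\cG_J^0\oplus\cG_J^1 .
\]
The construction is equivariant, and symmetric in the two Lagrangians.

Let $J_0,J_1$ be transversal Lagrangians with $J=(J\cap J_0)\oplus(J\cap J_1)$. The Lagrangians transversal to $J_1$ are the graphs of quadratic forms $Q$ on $J_0$, and $J\cap S^+$ is the radical of $Q|_{J\cap J_0}$. Restriction of forms is a smooth map. So on this chart
\begin{equation}\label{eq:chart}
\cG_J\simeq\text{the pull-back of }\Gamma_{J\cap J_0}.
\end{equation}
In particular, the stalk of $\cG_J$ is a line in degree $\dim(J\cap S^+)$, and it belongs to the summand of the same parity.

\subsection{Crossing a Fence}

\begin{lemma}\label{lem:fence}
Let $J,J'$ be Lagrangians such that $I=J\cap J'$ has codimension one in each. There is a morphism $\cG_{J'}\to\cG_J[1]$, equivariant for the stabilizer of $(J,J')$, with the following property.

Let a torus fix $J,J'$ and $S^+$, and act on $J'/I$ with weight $\alpha\ne0$. Then the map of equivariant stalks at $S^+$ is an isomorphism if $\dim(J'\cap S^+)<\dim(J\cap S^+)$. Otherwise it is a nonzero multiple of $\alpha$.
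\end{lemma}

\begin{proof}
The two gerbes are identified by $\det J'=\det J\otimes(J'/I)^2$. The Grassmannian is covered by charts \eqref{eq:chart}, adapted to both $J$ and $J'$, with $J_0=J$ or $J_0=J'$. On such a chart, take the Fourier transform of the Gysin map $\C_I\to\C_J[2]$, or of the restriction $\C_{J'}\to\C_I$, respectively. This gives a morphism $\cG_{J'}\to\cG_J[1]$. Its components under $v\mapsto-v$ are
\[
\cG^0_{J'}\to\cG^1_J[1],\qquad \cG^1_{J'}\to\cG^0_J[1].
\]
Each is nonzero wherever its source and target are, since the Fourier transform is an equivalence.

A morphism of the first kind is the same as a morphism of perverse sheaves on the divisor $\{J\cap S^+\ne0\}$, from the top perverse cohomology of the restriction of $\cG^0_{J'}$ to an intersection complex. Such morphisms form a sheaf, and they are determined at the generic point. There the two local systems are canonically isomorphic. So the local morphisms can be rescaled to glue. The result is equivariant because the stabilizer is connected. The second component is treated by Verdier duality.

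Now let $S^+$ be fixed by the torus. We can split off a stable symplectic plane, orthogonal to $I$, compatibly with $J,J'$ and $S^+$. In this plane the line of $S^+$ equals that of $J$ or that of $J'$. Move this line and keep the rest fixed. In a product chart, the forms are $zx^2\oplus Q_0$ with $z\in\C$, so we may assume $I=0$.

In the first case, our morphism is the restriction $\C_{\mathbb A^1}\to\C_{\{0\}}$. In the second, it is a nonzero morphism $\C_{\{0\}}\to\C_{\mathbb A^1}[2]$. Both have unique equivariant lifts. The stalk of the latter is a nonzero multiple of the Euler class $\pm2\alpha$ of the $z$-line.
\end{proof}

\subsection{The Space of Langlands Parameters}

Let $\check G(\xi)$ be the connected centralizer of $\exp(2\pi i\xi)$. Let $\check P(\xi)$ be its parabolic subgroup with roots $\beta(\xi)\in\N$. Let $\cY$ be the union of the $\check G(\xi)$-conjugacy classes meeting $Y$. The quotient $\cY/\check P(\xi)$ is a union of components of the stack of geometric parameters of \cite{ABV}.

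The space $F\oplus\bar F$ of Section~\ref{subsec:quadrics} depends only on $\xi+\Lambda$. Over $\cY$ it contains the Lagrangian subbundle $S^+$.

\begin{lemma}
The line bundle $\det S^+$ has a square root on $\cY$. Let $J$ be a $T$-stable Lagrangian. Then this square root is, in a unique way, a square root of $\det J\otimes\det S^+$ equivariant for the connected stabilizer of $J$ in $\check G(\xi)$.
\end{lemma}

\begin{proof}
On a component of $\cY$, let $s$ be the orthogonal similitude of $y$. Write $S^+=\bigoplus_xU_x\otimes U'_x$, where $U_x$ is the orthogonal eigenbundle for $x$ and $U'_x$ is the symplectic eigenbundle for $i/x$. The bundles $U_x\oplus U_{-x}$ and $U'_x\oplus U'_{-x}$ are trivial. Also $U_x^*\simeq U_{s/x}$ and $(U'_x)^*\simeq U'_{-s/x}$. In $\operatorname{Pic}/2$,
\[
\det S^+=\sum_x\operatorname{rk}U'_x\cdot\det U_x+\sum_x\operatorname{rk}U_x\cdot\det U'_x .
\]
The terms cancel in pairs, under $x\mapsto-s/x$ in the first sum and $x\mapsto s/x$ in the second. The fixed terms have even coefficients, since $y$ is conjugate into $T$.

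The obstruction to equivariance is a double cover of a connected group, which splits if it splits over $T$. It does, because at $y\in Y$ the weight of $\det J\otimes\det S^+$ is twice that of $\det(J\cap S^+)$.
\end{proof}

Fix this square root. Let $\cL_J$ be the pull-back of $\cG_J$ to $\cY$, and put $\cL_\xi=\cL_F$. It is a $\check P(\xi)$-equivariant complex. Within the coset $\xi+\Lambda$ it depends only on $F$, which is the multi-signature of \cite{Ko}.

\section{Comparison of the Two Sides}

We show that the theta sheaf produces the lattices of Definition~\ref{def:lattice}. We then identify the Langlands parameters under the resulting equivalence.

\subsection{Complexes Attached to Paths}

For $\gamma=(\xi)$, let $\cB_\gamma$ be the constant sheaf on the $\check P(\xi)$-orbit of $\exp(\pi i\xi)$. This orbit is a closed affine space.

If $\xi'-\xi$ is a step, then $\check P(\xi)$ and $\check P(\xi')$ contain a common Borel subgroup $B\supset T$ of $\check G(\xi)$. We obtain $\cB_{(\gamma,\xi')}$ from $\cB_\gamma$ by restricting the equivariance to $B$ and taking the direct image along $\check P(\xi')\times^B\cY\to\cY$. We call the latter operation \emph{averaging}. Each $\cB_\gamma$ is the direct image of the constant sheaf of a smooth variety under a proper map, so it is semisimple.

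\begin{fact}\label{fact:abv}
(1) The irreducible representations $\varpi$ of the pure inner forms of $\bG$ with infinitesimal character $\xi$ correspond to the simple perverse sheaves $\IC(\varpi)$ on the stack of geometric parameters. The support of $\IC(\varpi)$ is the closure of the orbit $O_\varpi$ of the Langlands parameter.

(2) Each $\IC(\varpi)$ is self-dual, with stalks in degrees congruent to $\dim O_\varpi$ modulo $2$. The stalks of $\cB_\gamma$ are in even degrees.

(3) The multiplicity of $\varpi'$ in $\St\varpi$ equals the multiplicity of the local system of $\varpi$ in the cohomology sheaves of $\IC(\varpi')$.

(4) Pair the Grothendieck groups so that the $\varpi$ and the $\IC(\varpi)[-\dim O_\varpi]$ are dual bases. Then translation onto the walls is transposed to restriction from $\check P(\xi)$ to $B$, and translation out of the walls is transposed to averaging.
\end{fact}

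For (2) see \cite{LV}. For the rest see \cite[Thms.~1.18 and~1.24, Cor.~1.25, Chaps.~16--17]{ABV} and \cite{V82}.

We write $\Ext_{\check P}$ for the product of the $\check P(\xi)$-equivariant extension groups over all degrees. It is a finitely generated $\hat Z_\xi$-module, and $\hat R\otimes\Ext_{\check P}=\Ext_T$. Let $\check{\mathcal P}_\xi$ be the category of summands of finite sums of the $\cB_\gamma$ ending at $\xi$, with morphisms $\Ext_{\check P}$. Put
\[
\check\Phi(\cB)=\Ext_{\check P}(\cL_\xi,\cB).
\]
Since $\cY^T=Y$, the localization theorem \cite{GKM} grades $\mathbb K\otimes\check\Phi(\cB)$ by $Y$. So the double dual $\check\Phi(\cB)^{**}$ is a lattice.

\begin{proposition}\label{prop:dual}
The functor $\check\Phi^{**}$ is fully faithful on $\check{\mathcal P}_\xi$. There are isomorphisms $\check\Phi(\cB_\gamma)^{**}\simeq\mathsf M_\gamma$ under which $1_\gamma$ lies in the image of $\check\Phi(\cB_\gamma)$.
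\end{proposition}

\begin{proof}
\textbf{Step 1. Localization.}
Let $\fp\subset\hat R$ have height one. If $\fp$ is not generated by a root, then $\Ext_T$ localized at $\fp$ is computed on $Y$. If $\fp=(\beta)$, it is computed on the fixed locus of the torus $\ker\beta$.

Let $\check G_\beta$ be the centralizer of $\ker\beta$. Its derived group is $SL(2)$. Hence the fixed locus is a disjoint union of points of $Y$ and of conjugacy classes $\check G_\beta/T$. Each of the latter contains two points $y,y'$ of $Y$.

By Lemma~\ref{lem:fence}, all the $\cL_J$ become isomorphic after localization at $(\beta)$, since no $\alpha$ vanishes on $\ker\beta$. Choose for $J$ the sum of the weight spaces that are positive at a generic real point of $\{\beta=0\}$. Then $J$ is $\check G_\beta$-stable, and $\cL_J$ is a shifted constant sheaf on $\check G_\beta/T$.

\textbf{Step 2. The lattices.}
The assertion is clear for $\gamma=(\xi)$. For $\gamma'=(\gamma,\xi')$, adjunction gives $\check\Phi(\cB_{\gamma'})=\Ext_T(\cL_{\xi'},\cB_\gamma)$. The Lagrangian of $\xi'$ arises from that of $\xi$ by replacing $-\alpha$ with $\alpha$, for each $\alpha$ with $\alpha(\xi)=-\frac12$ and $\alpha(\xi')=\frac12$. Composing the morphisms of Lemma~\ref{lem:fence} gives
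\[
\hat R\otimes\check\Phi(\cB_\gamma)\longrightarrow\check\Phi(\cB_{\gamma'}).
\]
This map is an isomorphism at every prime $(\beta)$. On the stalk at $y\in Y$, it is a nonzero constant times the product of those $\alpha$ for which $y^\alpha=i$. This is the rule of Definition~\ref{def:lattice}, and it carries $1_\gamma$ to $1_{\gamma'}$. The gradings agree because the fixed point $(w,y)$ of $\check P(\xi')\times^B\cY$ maps to $wy$.

\textbf{Step 3. Freeness.}
By adjunction, $\Ext_{\check P}(\cB_\gamma,\cB_{\gamma'})$ is isomorphic to some $\Ext_{\check P}(\cB_{(\xi_0)},\cB_{\gamma''})$, linearly over $\hat R^W$. The latter is the equivariant cohomology of a costalk for a connected group. It is free by Fact~\ref{fact:abv}(2). Thus $\Ext_{\check P}(\cB_\gamma,\cB_{\gamma'})$ is maximal Cohen--Macaulay, hence free over $\hat Z_\xi$.

\textbf{Step 4. Full faithfulness.}
By Step 3, it suffices to check this in height one, after extending scalars to $\hat R$. On isolated fixed points it is clear.

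Consider a class $\check G_\beta/T$. A Borel subgroup of $\check G_\beta$ contained in $\check P(\xi)$ has two closed orbits and one open orbit on it. All stabilizers are connected, since $\beta$ is primitive. After localization, $\cB_\gamma$ may be replaced by the direct image from the fixed locus of $\ker\beta$ in its smooth source. By the decomposition theorem, this is a sum of shifted constant sheaves on the three orbit closures. By Step 1, their images under our functor are
\[
\hat R_\fp\text{ in degree }y,\qquad
\hat R_\fp\text{ in degree }y',\qquad
\{(h,h')\in\hat R_\fp^2:h\equiv h'\bmod\beta\}.
\]
The graded maps between these modules are generated by identities, the two projections, and the inclusions $h\mapsto(\beta h,0)$ and $h\mapsto(0,\beta h)$. These are the restriction and Gysin maps. They give exactly the corresponding extension groups, which are those of $\PP^1$ and its two fixed points.
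\end{proof}

\begin{theorem}\label{thm:equiv}
There is an equivalence between the category of projective objects of $\mathcal C_\xi$ and $\check{\mathcal P}_\xi$, sending $P_\gamma$ to $\cB_\gamma$. Extend $\check\Phi$ through this equivalence to a right exact functor on $\mathcal C_\xi$. Then there is a surjective natural transformation $\check\Phi\to\Phi$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:group} and~\ref{prop:dual}, both categories are equivalent to the category of summands of sums of the lattices $\mathsf M_\gamma$. Under these equivalences $\check\Phi^{**}\simeq\Phi$. The image of $\check\Phi\to\check\Phi^{**}$ is a subfunctor containing every $1_\gamma$. By the last assertion of Proposition~\ref{prop:group}, it is all of $\Phi$.
\end{proof}

\subsection{Identification of Langlands Parameters}

Let $\cI_\varpi$ be the simple perverse sheaf corresponding to the projective cover of $\varpi$. We do not need to know that it equals $\IC(\varpi)$, but only its support.

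\begin{proposition}\label{prop:support}
The support of $\cI_\varpi$ is $\overline{O_\varpi}$. Moreover, a simple equivariant perverse sheaf having a nonzero extension with an object of $\check{\mathcal P}_\xi$ belongs to $\check{\mathcal P}_\xi$.
\end{proposition}

\begin{proof}
The multiplicity of $\cI_\varpi$ in $\cB_\gamma$ is $\dim\Hom(P_\gamma,\varpi)$. So is the multiplicity of $\IC(\varpi)$. For $\gamma=(\xi)$ this is the Langlands parameter of the spherical representation, and the inductive step is Fact~\ref{fact:abv}(2),(4).

The same induction shows that the sheaves of the other pure inner forms do not occur. Thus the simple objects of $\check{\mathcal P}_\xi$ are the $\IC(\varpi)$ for representations $\varpi$ of the split form. If two simple sheaves have a nonzero extension, some local system on an orbit occurs in the cohomology of both. By Fact~\ref{fact:abv}(3) they belong to the same form. This proves the second assertion.

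Since $\cI_\varpi$ and $\IC(\varpi)$ occur in the same $\cB_\gamma$, the first assertion follows from this claim: \emph{every simple object $\cI$ of $\check{\mathcal P}_\xi$ is a summand of some $\cB_\gamma$ with the same support.}

Let $\xi$ be dominant for $B$. There is a path from $\xi$ to any regular $B$-dominant point of $\xi+\Lambda$ along which the parabolic subgroups decrease. To see this, extend the roots of $B$ to a positive system of $\check G$, which we may take to be the standard one. Repeat the step $(\frac12,\dots,\frac12)$ many times, and then use steps whose $\lambda$- and $\nu$-coordinates are nonincreasing. This leads deep into the chamber, where any two points are joined through regular points.

So, up to multiplicities and shifts, paths realize restriction to $B$, averaging to $\check P(\xi)$, and convolution with each simple reflection. It therefore suffices to prove the claim for regular $\xi$. We use induction on the dimension of the support $\overline O$.

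If $O$ is closed, it is the $B$-orbit of some $y\in Y$, and the stabilizer is connected. Start the path at a regular dominant $\xi_0$ with $\exp(\pi i\xi_0)=y$.

If $O$ is not closed, some simple root is a complex descent, or is real and satisfies the parity condition. Otherwise the real roots would form a nonempty system spanned by simple roots, all failing the parity condition. By Vogan duality \cite{V82}, the corresponding Cartan subgroup of $\bG$ would have imaginary roots, all compact. This is impossible in a split group.

By \cite{LV}, $\cI$ is then a summand with full support of the convolution of this simple reflection with a simple sheaf of smaller support. The local system of the latter occurs in the cohomology of $\cI$, so that sheaf belongs to the split form. This completes the induction.
\end{proof}

\section{Computation of the Obstruction}\label{sec:final}

It remains to compute $\check\Phi$ on an irreducible representation $\varpi$ and on its standard module. Write
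\[
O=O_\varpi,\qquad \cI=\cI_\varpi,\qquad \cL=\cL_\xi .
\]
By right exactness, $\check\Phi(\varpi)=\check\Phi(\cI)/\mathcal J$, where $\mathcal J$ is generated by the images of all noninvertible morphisms from simple objects of $\check{\mathcal P}_\xi$ to $\cI$. Let $\mathcal J_0\subset\mathcal J$ be generated by those whose source is supported in $\overline O$.

The representation $\varpi$ occurs once in $\St\varpi$, and the other constituents have strictly larger orbits. By Proposition~\ref{prop:support} we therefore have surjections
\begin{equation}\label{eq:surj}
\check\Phi(\cI)/\mathcal J_0\twoheadrightarrow\check\Phi(\St\varpi)\twoheadrightarrow\check\Phi(\varpi).
\end{equation}

The complex $\cL$ is the sum of a complex with even stalks and one with odd stalks. By Fact~\ref{fact:abv}(2) and \cite[Cor.~2.9]{JMW}, we have the following extension property. A morphism from $\cL$, or from a simple perverse sheaf, to a shifted simple perverse sheaf extends to $\cY$ from any invariant open subset.

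\begin{lemma}\label{lem:span}
The space $\check\Phi(\cI)/\mathcal J_0$ vanishes unless $\cL|_O\simeq\cI[-k]|_O$ for some $k$. In that case it is spanned by any $u\colon\cL\to\cI[-k]$ extending this isomorphism.
\end{lemma}

\begin{proof}
Let $h\colon\cL\to\cI[j]$. Starting from $\cY\setminus\overline O$, add the orbits of $\overline O$ one at a time, keeping the set open. Let $\iota\colon O'\to\cY$ be the first orbit on whose addition $h$ becomes nonzero. On the open set so obtained, $h$ factors as $\cL\to\iota_*\iota^*\cL\to\cI[j]$.

The middle term is the restriction of a shift of a simple perverse sheaf $\cI'$ supported on $\overline{O'}$. Both arrows extend to $\cY$, and $\cI'\in\check{\mathcal P}_\xi$ by Proposition~\ref{prop:support}. Their composite lies in $\mathcal J_0$ unless the second arrow is invertible. In that case $O'=O$, and the composite can be taken to be a multiple of $u$. Subtract the composite from $h$ and continue.
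\end{proof}

In the next two lemmas we assume that $u$ exists.

\begin{lemma}\label{lem:weight}
One has $u\notin\mathcal J$ if and only if $\pH^k(u)\ne0$.
\end{lemma}

\begin{proof}
A noninvertible morphism between shifted simple perverse sheaves vanishes on perverse cohomology. This gives one implication.

Conversely, suppose that $\pH^k(u)=0$. On the open set $U=\cY\setminus(\overline O\setminus O)$, the map $u$ is the adjunction morphism $\cL\to\iota_*\iota^*\cL$ for the orbit $O$. We may replace $\cL$ by its summand that is nonzero on $O$.

The corresponding summand of the theta sheaf underlies a pure complex of Hodge modules, of weight $w$ say. Its stalks are pure, since by \eqref{eq:chart} each is the stalk at the origin of a conic pure complex. So $\cL$ has weights $\le w$, and $u|_U$ is a morphism of complexes of mixed Hodge modules with target pure of weight $w$.

The weight structure on mixed Hodge modules over the quotient stack \cite{Tu} gives a triangle $\cL'\to\cL\to\mathcal A$, with $\cL'$ of weights $<w$ and $\mathcal A$ pure of weight $w$. As $\mathcal A$ is semisimple, we may discard a summand and assume that $\cL\to\mathcal A$ is onto in perverse cohomology. For weight reasons, $u|_U$ factors through $\mathcal A$. The resulting map $\mathcal A\to\cI[-k]$ vanishes on perverse cohomology, so its components are noninvertible.

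Extend all these maps to $\cY$. By Proposition~\ref{prop:support}, we obtain an element of $\mathcal J$ that agrees with $u$ on $U$. By Lemma~\ref{lem:span}, $u\in\mathcal J$.
\end{proof}

\begin{lemma}\label{lem:link}
One has $\pH^k(u)\neq0$ if and only if $\ob(\phi)=0$, where $\phi$ is the parameter of $\varpi$.
\end{lemma}

\begin{proof}
Let $y\in O$ be as in Section~\ref{subsec:quadrics}. Decomposing under $\xi$ and $\tilde\xi$ shows that $N$ is a complement, in $\operatorname{Lie}\check G(\xi)$, to the sum of $\operatorname{Lie}\check P(\xi)$ and the centralizer of $y$. So $t\mapsto\exp(-t)y\exp(t)$ is a transversal slice to $O$.

On this slice $\cI$ is a skyscraper. By \eqref{eq:morse} and the exactness of $\Psi$, we have $\pH^k(u)\ne0$ if and only if the line $\cL_y$ maps to zero in $H^*(\Lk,\cL)$. By \eqref{eq:chart}, with $S^+$ fixed and $\exp(t)F$ moving, $\cL|_N$ is the pull-back of $\Gamma_C$ under $t\mapsto Q_t$. This settles the case $c=0$.

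Let $c\ge1$, and let $\Gamma^{\mathrm{ev}}$ be the summand of $\Gamma_C$ whose stalks lie over the forms of even rank. The cohomology of a quadric of rank $r$ in $\PP(C)$ consists of the powers of the hyperplane class up to the $(c-2)$-nd and, for even $r$, one further class in degree $2c-r-2$. The monodromy of this class is the square root of the discriminant.

The universal quadric is smooth, so the direct image of its constant sheaf is semisimple. Comparing cohomology sheaves, this direct image is
\[
\Gamma^{\mathrm{ev}}[2-c]\ \oplus\ \bigoplus_{j=0}^{c-2}\C[-2j].
\]
The stalk of the first summand at $0$ is $H^{2c-2}(\PP(C))$. By proper base change, $\cL_y$ maps to zero on $\Lk$ exactly when the point class vanishes on $\mathcal Q_\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $\varpi$ be the Harish-Chandra module of $\Pi\boxtimes\pi$, and let $M$ be the kernel of $\St\varpi\to\varpi$. By Lemma~\ref{lem:auto}, the two multiplicities in \eqref{eq:main} are $\dim\Phi(\varpi)$ and $\dim\Phi(\St\varpi)$.

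If $\ob(\phi)\ne0$, then $\check\Phi(\varpi)=0$ by Lemmas~\ref{lem:span}--\ref{lem:link}. Hence $\Phi(\varpi)=0$ by Theorem~\ref{thm:equiv}.

If $\ob(\phi)=0$, the same lemmas show that the three spaces in \eqref{eq:surj} are all zero or all one-dimensional. So $\check\Phi(M)\to\check\Phi(\St\varpi)$ is zero. Since $\check\Phi(M)\to\Phi(M)$ is onto, $\Phi(M)\to\Phi(\St\varpi)$ is zero as well. Therefore $\Phi(\St\varpi)\simeq\Phi(\varpi)$.
\end{proof}

Together with Section~\ref{sec:red}, this proves Theorem~\ref{thm:main}.

\end{document}
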